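\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheoremstyle{thm}{}{}{\itshape}{}{\bfseries}{. ---}{0.5em}{}
\newtheoremstyle{dfn}{}{}{}{}{\bfseries}{. ---}{0.5em}{}
\newtheoremstyle{step}{}{}{}{}{\bfseries}{:}{0.5em}{}
\theoremstyle{step}
\newtheorem{step}{Step}
\swapnumbers
\theoremstyle{thm}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{dfn}
\newtheorem{dfn}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\mr}{\mathrm}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\GL}{\mathrm{GL}}
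\newcommand{\Av}{\mathrm{Av}}

\begin{document}
\title[Isocrystals and Hecke eigenmodules]
{Langlands correspondence for isocrystals and Hecke eigenmodules of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We refine Abe's Langlands correspondence for overconvergent $F$-isocrystals on curves over finite fields to a theorem on arithmetic $\mathscr{D}$-modules over moduli stacks of vector bundles. Take a geometrically irreducible isocrystal with arbitrary ramification, and an arbitrary level. The associated space of cusp forms has a basis of trace functions of simple Hecke eigenmodules of that same level. Moreover, any simple holonomic module either is a component of such an eigenmodule, or is asymptotically orthogonal to all these cusp forms. The same results hold for $\ell$-adic sheaves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

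\section*{Introduction}
V. Drinfeld \cite{Dr1} and G. Laumon \cite{Lau} proposed that the cusp form attached to a local system on a curve should be the trace function of a sheaf. In the unramified case, their conjecture reads as follows.

\begin{conj*}[cf.\ {\cite[1.3]{FGV}}]
Every geometrically irreducible local system of rank $r$ on a proper smooth curve is the eigenvalue of a perverse Hecke eigensheaf on the stack of vector bundles of rank $r$, irreducible on each component.
\end{conj*}

E. Frenkel, D. Gaitsgory and K. Vilonen proved it over finite fields \cite{FGV}, using L. Lafforgue's theorem \cite{Laf}, and Gaitsgory proved it in general \cite{Ga1}. The $p$-adic counterpart of Lafforgue's theorem is due to T. Abe \cite[Theorem 4.2.2]{Ab}. It is a bijection $\E\mapsto\pi_\E$ between irreducible overconvergent $F$-isocrystals and cuspidal representations, and it allows any ramification.

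We lift Abe's theorem from functions to arithmetic $\mathscr{D}$-modules, for every geometrically irreducible $\E$ and every level $K$. The space $\pi_\E^K$ is usually not a line, and its dimension may grow like a power of the size of the ground field. Thus one eigenobject cannot account for it. Theorem \ref{main} shows that eigenobjects account for all of it: $\pi_\E^K$ has a basis of trace functions of simple Hecke eigenmodules of level $K$. The theorem also identifies the eigenmodules. As the ground field grows, the projection to $\pi_\E^K$ of the trace function of a simple module of weight $0$ either tends to $0$, or is exactly that trace function, and in the second case the module is a component of an eigenmodule. It follows that the Jordan--H\"older constituents of eigenmodules are eigenmodules. It also follows that $\pi_\E^K$ has a canonical basis, up to scalars, whenever its dimension does not depend on the ground field.

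We take the theorems of Lafforgue and Abe as input, and argue with trace functions over all finite extensions at once. The averaging operator of \cite{FGV} turns out to be the projector onto $\pi_\E^K$, up to a scalar which tends to $1$. The leading term of this projector is a self-adjoint idempotent with integer entries, so it is diagonal. This gives the dichotomy up to terms of lower weight. To remove those terms, we use Whittaker averaging at one point, the global Whittaker expansion, and the symmetry of weights given by the hard Lefschetz theorem.
\medskip

Let us review the earlier work in the ramified case, which concerns $\ell$-adic sheaves. Drinfeld treated unipotent ramification in rank $2$ \cite{Dr2}. J. Heinloth treated indecomposable unipotent ramification in rank at most $3$ \cite{He}. Several rigid local systems are covered by \cite{HNY} and \cite{KY}. The recent preprints \cite{OA} construct nonzero perverse eigensheaves with Borel level for Zariski dense parameters with tame unipotent monodromy, under hypotheses on the genus and the characteristic. They also address fusion and singular supports, which we do not. The conjectural general picture is described in \cite{Ga2}.

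Several ideas in the proof come from elsewhere. That Hecke functors become exact after Whittaker averaging is a theme of \cite{Ga1} and \cite{FR}, and the local form of the averaging is that of \cite{BGMRR}. Detecting weights and irreducibility by $L^2$-norms is N. Katz's method \cite{Ka}. Recognizing basis elements by almost orthonormality and invariance under an involution is modeled on the theory of canonical bases \cite[Ch.~14]{Lu}.
\medskip

In \S\ref{prelim} we collect what we need on trace functions. In \S\ref{operators} we study the averaging operator and the two Whittaker operators. In \S\ref{langlands} we state and prove the theorem, and give some applications.

\subsection*{Conventions and notations}
We fix a field $k$ with $q=p^s$ elements, and $k_n$ is its extension of degree $n$. We fix a prime $\ell\neq p$ and isomorphisms $\Qp\cong\mb{C}\cong\Ql$. Weights and half-integral Tate twists are defined through them. We fix a nontrivial additive character $\psi$ of $k$, and extend it to $k_n$ by the trace. The symbol $\mr{Frob}$ denotes the geometric Frobenius. A \emph{constant twist} is the tensor product with a rank one object on $\mr{Spec}(k)$.

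\section{Preliminaries}\label{prelim}

\subsection{Modules and trace functions}
\subsubsection{}\label{facts}
Let $\Lambda$ be $\Qp$ or $\Ql$, and let $Y$ be a quasi-projective scheme over $k$. For $\Lambda=\Qp$, a \emph{module} on $Y$ is a holonomic arithmetic $\mathscr{D}$-module with Frobenius structure and coefficients in $\Qp$, as in \cite[\S1.4, \S2.4]{Ab}. For $\Lambda=\Ql$, it is a perverse Weil sheaf. \emph{Smooth objects} are overconvergent $F$-isocrystals and lisse Weil sheaves respectively. We write $f^+,f_+,f_!$ in both theories, and $f^*:=f^+[e]$ if $f$ is smooth of relative dimension $e$. A module is \emph{geometrically simple} if it remains simple over every $k_n$.

A \emph{function} on $Y$ is a family $f=(f_n)_{n\geq1}$ of maps $f_n\colon Y(k_n)\to\mb{C}$. A complex $M$ has a trace function $t_M$. We use the following facts in both theories.
\begin{enumerate}
\item[(F1)] There are six functors, satisfying base change and the K\"unneth, projection and trace formulas. Modules have finite length. The simple ones are the intermediate extensions of shifted irreducible smooth objects (\cite{BBD}; \cite[\S1]{AC}, \cite[\S1, A.3]{Ab}).
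\item[(F2)] A simple module is a constant twist of a pure one, so it has a weight in $\mb{R}$ (\cite{Laf}, \cite{De2}; \cite{AE}, \cite{Ke1}). The functor $f^*$ raises weights by $e$, and proper push-forward preserves purity. The $\nu$-th cohomology module of a pure complex of weight $w$ is pure of weight $w+\nu$. A pure module is semisimple after forgetting Frobenius (\cite[\S5]{BBD}; \cite[\S4]{AC}).
\item[(F3)] The trace functions of the simple modules are linearly independent over $\mb{Z}$. This is the \v{C}ebotarev theorem (see \cite[A.4]{Ab} and \cite{Ke1} for $\Lambda=\Qp$).
\item[(F4)] A simple $p$-adic module has a \emph{companion}, namely a simple $\ell$-adic module with the same trace function. Indeed, irreducible isocrystals on smooth schemes have irreducible companions (\cite[Theorem 4.2]{AE}, \cite{Ke1}), and intermediate extension preserves equality of trace functions (\cite[4.3.11]{AC}).
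\end{enumerate}

\begin{dfn}
A function on $Y$ is \emph{virtual} if it is a $\mb{Z}$-linear combination of trace functions of modules. A function on an algebraic stack is virtual if its pull-back to every quasi-projective scheme is virtual.
\end{dfn}

Virtual functions are stable under pull-backs, products, and summation along the fibers of a morphism of quasi-projective schemes. Virtuality can be checked on a stratification. The notion refers to $\Lambda$. By (F3) and (F4), a $p$-adically virtual function is $\ell$-adically virtual, and its $\ell$-adic constituents are the companions of its $p$-adic constituents.

\subsection{Norms and weights on quotient stacks}
\subsubsection{}
Let $\U=[Y/G]$, where $G=\GL_m$ and $Y$ is quasi-projective. Modules on $\U$ are defined by smooth descent (see \cite[\S2.1]{Ab} for $\Lambda=\Qp$). Thus a module $M$ gives a module $M_Z$ on each quasi-projective $Z$ smooth over $\U$. For a $\U$-morphism $u\colon Z\to Z'$ of such schemes, $M_Z$ is a shift of $u^+M_{Z'}$, as one sees by factoring $u$ through $Z\times_\U Z'$. Every $k_n$-point of $\U$ lifts to $Y$, so $t_M$ is defined.

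\begin{lem}\label{descent}
The functor $M\mapsto M_Y$ is fully faithful, and its image is stable under subquotients. The trace functions of the simple modules on $\U$ form a basis of the group of virtual functions on $\U$.
\end{lem}
\begin{proof}
Let $\mr{act},\mr{pr}\colon G\times Y\to Y$ be the action and the projection. The functor $\mr{pr}^*$ is fully faithful by the K\"unneth formula. It preserves simple objects: this is \cite[4.2.6]{BBD} for $\Ql$, and follows for $\Qp$ from (F3) and (F4). Hence its image is stable under subquotients. The same holds for $\mr{act}^*$, and for $G\times G$ in place of $G$.

Any isomorphism $\mr{act}^*M\cong\mr{pr}^*M$ can therefore be normalized to be the identity on $\{1\}\times Y$. It then satisfies the cocycle condition, and is compatible with all morphisms and subobjects. This proves the first assertion. Let $M$ be a simple constituent of the pull-back to $Y$ of a virtual function on $\U$. By (F3), $\mr{act}^*M\cong\mr{pr}^*M'$ for some constituent $M'$. Restriction to $\{1\}\times Y$ gives $M'\cong M$, so $M$ descends.
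\end{proof}

\subsubsection{}\label{orth}
Put
\[
\langle f,g\rangle_n:=\sum_{b\in\U(k_n)}\frac{f_n(b)\overline{g_n(b)}}{\#\mr{Aut}(b)},
\qquad \|f\|_n^2:=\langle f,f\rangle_n .
\]
Let $M,M'$ be simple $\ell$-adic modules of weight $0$. Then
\[
\langle t_M,t_{M'}\rangle_n
=\mr{Tr}\bigl(\mr{Frob}^n\mid\mr{Hom}_{\overline{k}}(M',M)\bigr)+O(q^{-n/2})
\]
(cf.\ \cite[1.7]{Ka}). To see this, we pass to $Y$. The stalk estimates for intermediate extensions show that a nowhere dense part of the support of $M$ contributes $O(q^{-n})$ to $\|t_M\|_n^2$. If the two supports agree, we apply the trace formula and \cite{De1} on a smooth dense open subset.

Frobenius acts semisimply on this Hom space, because tensor products of irreducible representations are semisimple. Its eigenvalues have absolute value $1$. Hence the simple modules of weight $0$ are orthonormal for the pairing
\[
(f,g):=\lim_{T\to\infty}\frac1T\sum_{n\leq T}\langle f,g\rangle_n .
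\]
By (F4), this holds for $\Qp$ too. In particular, the constituents of a virtual function $f$ all have weight $\leq0$ if and only if $\|f\|_n$ is bounded. They all have weight $<0$ if and only if $\|f\|_n\to0$, in which case we say that $f$ has \emph{negative weight}.

\subsubsection{}\label{dagger}
Define an additive involution $\dagger$ of the $\ell$-adically virtual functions by
\[
(t_M^\dagger)_n:=q^{-nw}\,t_{M,n}\qquad\text{for $M$ simple of weight $w$.}
\]
A function of negative weight which is fixed by $\dagger$ is zero. The involution commutes with extension of $k$, and with multiplication by the trace function of a Frobenius module of weight $0$. It commutes with $f\mapsto q^{-ne/2}f\circ h$, for $h$ smooth of relative dimension $e$.

It also commutes with summation along the fibers of a projective morphism $g$. Indeed, let $M$ be simple of weight $w$. The cohomology module $\mathscr{H}^\nu g_+M$ has weight $w+\nu$. The relative hard Lefschetz theorem \cite[5.4.10]{BBD} gives $\mathscr{H}^{-\nu}g_+M\cong(\mathscr{H}^{\nu}g_+M)(\nu)$. Thus $\dagger$ multiplies the trace function of $g_+M$ by $q^{-nw}$.

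\subsubsection{}
Our stacks will be increasing unions of open substacks $\U$ as above. A module on such a stack is a compatible system of modules on these substacks. A virtual function is then uniquely a locally finite combination of trace functions of simple modules. Negative weight and $\dagger$ are understood on each $\U$.

\section{Operators on automorphic functions}\label{operators}

\subsection{Bundles and cusp forms}
\subsubsection{}\label{setting}
Let $X$ be a geometrically connected proper smooth curve of genus $g_X$ over $k$, and let $r\geq2$. A \emph{level} is an effective divisor $N$ together with a smooth connected closed subgroup $H\subset\mr{Res}_{N/k}\GL_r$. Put $U:=X\setminus N$. Let $\B=\coprod_d\B^d$ be the stack of vector bundles $\M$ of rank $r$ with a reduction of $\M|_N$ to $H$, where $d=\deg\M$. It is smooth, and its quasi-compact open substacks are of the form $[Y/\GL_m]$.

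Let $F_n$ be the function field of $X\otimes k_n$, and $\mb{A}_n$ its ring of ad\`eles. Let $K_n$ be the group of integral points of $\GL_r(\mb{A}_n)$ whose reduction lies in $H(k_n)$. Since $H$ is connected,
\[
\B(k_n)=\GL_r(F_n)\backslash\GL_r(\mb{A}_n)/K_n .
\]
Here $g$ corresponds to the sheaf of row vectors $\xi$ such that $\xi g$ is integral. We write $K(N)$ for the principal congruence subgroup, in any rank.

Let $U_m$ be the scheme of reduced effective divisors of degree $m$ on $U$. A smooth object $\mc{G}$ on $U$ gives a smooth object $\mc{G}^{(m)}$ on $U_m$, by descent of $\mc{G}^{\boxtimes m}$. Its trace at $D$ is $\prod_{x\in D}\mr{Tr}(\mr{Frob}_x\mid\mc{G})$. A \emph{modification of type $i$ at $D$} is a bundle $\M\subset\M'\subset\M(D)$ such that $\M'/\M$ is locally free of rank $i$ over $D$. It inherits the level structure. For $1\leq i\leq r$ and $D\in U_m(k_n)$, put $e:=mi(r-i)$ and
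\[
(T_{D,i}f)(\M):=q^{-ne/2}\sum_{\M'}f(\M'),
\]
where $\M'$ runs over these modifications.

\subsubsection{}
We fix a geometrically irreducible smooth object $\E$ of rank $r$ on $U$ with determinant of finite order. Let $V$ be its $\ell$-adic companion, with $V=\E$ if $\Lambda=\Ql$. It is pure of weight $0$. By \cite[Theorem 4.2.2]{Ab} and \cite[VI.9]{Laf}, the restriction of $\E$ to $U\otimes k_n$ corresponds to a cuspidal representation $\pi_n$ of $\GL_r(\mb{A}_n)$. Put
\[
\Pi_n:=\pi_n^{K_n},
\]
a finite dimensional space of functions on $\B(k_n)$. We choose between the correspondence and its contragredient so that every $\varphi\in\Pi_n$ satisfies
\begin{equation}\label{eigen}\tag{$\star$}
T_{D,i}\,\varphi=t_{(\wedge^i\E)^{(m)}}(D)\,\varphi
\qquad\text{for all $i$, $m$ and $D\in U_m(k_n)$.}
\end{equation}

\begin{lem}\label{cusp}
(i) There is a quasi-compact open substack $\U^d\subset\B^d$ which contains the support of every cuspidal function on $\B^d(k_n)$, for every $n$.

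(ii) For $\varphi\in\Pi_n$, the norm of $\varphi|_{\B^d}$ does not depend on $d$.
\end{lem}
\begin{proof}
(i) Suppose that the Harder--Narasimhan slopes of $\M$ jump by more than $2g_X-2+\deg N$ at a subbundle $\M_1$. Then $\mr{Ext}^1(\M/\M_1,\M_1(-N))=0$. So the value of any function at $\M$ equals its constant term along $\M_1$. The bundles of degree $d$ without such a jump form a bounded family.

(ii) The central character is unitary, so the norm depends only on $d$ modulo $r$. Let $z\neq1$ be an $r$-th root of unity. Since $V$ is geometrically irreducible, $\pi_n\otimes z^{\deg}\not\cong\pi_n$. Thus $\sum_{d\bmod r}z^d\|\varphi|_{\B^d}\|^2=0$, which gives the claim.
\end{proof}

Let $(\varphi_\alpha)$ be an orthonormal basis of $\Pi_n$ for this norm. For any function $f$ on $\B^d(k_n)$, we put
\[
Pf:=\sum_\alpha\langle f,\varphi_\alpha|_{\B^d}\rangle_n\,\varphi_\alpha\in\Pi_n .
\]
Thus $Pf$ is defined on all of $\B(k_n)$, and its restriction to $\B^d$ is an orthogonal projection of $f$.

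\subsection{The averaging operator}
\subsubsection{}
Fix a closed point $y\in U$, and put $U^\circ:=U\setminus\{y\}$, an affine curve. Consider the stack of torsion sheaves of length $m$ supported in $U^\circ$. Laumon's sheaf is the intermediate extension to this stack of $(V^\vee)^{(m)}$, from the open substack of the sheaves $\mc{O}_D$ with $D$ reduced. Let $L$ be its trace function. It is virtual in both theories, since $\E^\vee$ yields the same function by (F4).

The function $L$ is a product of local factors $L_x$. Let $\beta_1,\dots,\beta_r$ be the eigenvalues of $\mr{Frob}_x$ on $V^\vee$. Then $L_x(\mc{T})$ is the sum of $\prod_a\beta_a^{\mr{length}(\mc{T}_a/\mc{T}_{a-1})}$ over the chains $0=\mc{T}_0\subset\dots\subset\mc{T}_r=\mc{T}$. For every $j$, the function $h\mapsto L_x(\mr{Coker}\,h)$ on integral matrices in $\GL_j$ has Satake transform
\[
\prod_{a\leq r,\ b\leq j}\bigl(1-q_x^{(j-1)/2}\beta_az_b\bigr)^{-1}
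\]
(see \cite[\S3.3]{Lau} and \cite[\S10]{FGV}). For a function $f$ on bundles of rank $j$ over $X\otimes k_n$ with level structure, we put
\[
(\Av^mf)(\M):=q^{-nm(j-1)/2}\sum_{\M'\supset\M}L(\M'/\M)\,f(\M'),
\]
where $\M'/\M$ has length $m$ and is supported in $U^\circ$. This operator lies in the spherical Hecke algebra of the places of $U^\circ$. On a Hecke eigenfunction with parameter $\sigma$, it acts by the coefficient of $t^m$ in $L(U^\circ\otimes k_n,\sigma\otimes V^\vee,t)$. Finally, put
\[
c_n:=\det\bigl(1-q^{-n}\mr{Frob}^n\mid H^1_{\mr{c}}(U^\circ\otimes\overline{k},V\otimes V^\vee)\bigr).
\]
The cohomology group has weights $\leq1$. Thus $c=(c_n)$ is a virtual function on $\mr{Spec}(k)$ such that $c_n\neq0$ and $c_n\to1$.

\begin{prop}\label{av}
There is an integer $m_0$ such that for all $m\geq m_0$, all $n$ and $d$, and every function $f$ on $\B^{d+m}(k_n)$, we have
\[
q^{-nm}\Av^mf=c_n\,(Pf)|_{\B^d}.
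\]
\end{prop}
\begin{proof}
We first bound conductors. Let $\tau$ be an irreducible representation of $\GL_j$ over a local field, with a vector fixed by the principal congruence subgroup of exponent $\mu$. Apply the functional equation of \cite{GJ} to the characteristic function of that subgroup. Its zeta integral is a nonzero constant for a suitable coefficient. Its Fourier transform is supported on matrices with poles of order $\leq\mu$. Comparing the lowest terms of the two sides, the conductor exponent of $\tau$ is at most $j\mu$.

Now let $j\leq r$, and let $\sigma$ correspond to a cuspidal representation of $\GL_j(\mb{A}_n)$ with a $K(N)$-fixed vector. By the equality of local $\varepsilon$-factors \cite[VI.9]{Laf}, the total Swan conductor of $\sigma$ is at most $j\deg N$. Suppose that $\sigma$ is not a constant twist of $V$. Then $\sigma\otimes V^\vee$ has no $H^0_{\mr{c}}$ and no $H^2_{\mr{c}}$ on $U^\circ$. By the Grothendieck--Ogg--Shafarevich formula, its $L$-function is a polynomial of degree at most $j\kappa$, where $\kappa>0$ is independent of $j$, $\sigma$ and $n$.

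We show by induction on $j\leq r$ the following, for $m>j\kappa$ and functions $f$ of rank $j$ and level $K(N)$ on one component: $\Av^mf=\Av^mf_{\mr{cusp}}$, where $f_{\mr{cusp}}$ is the orthogonal projection to the cuspidal functions, and $\Av^mf=0$ if $j<r$. Since $\Av^m$ is given by finite sums, we may assume that $f$ has finite support.

Consider the constant term along a parabolic subgroup of type $(j_1,j_2)$. By the Iwasawa decomposition, it is a collection of functions of level $K(N)$ on the Levi subgroup. By the formula for the Satake transform, $\Av^m$ acts on these as a linear combination of the operators $\Av^{m_1}\otimes\Av^{m_2}$ with $m_1+m_2=m$. Each of them vanishes by induction. So $\Av^m(f-f_{\mr{cusp}})$ is cuspidal. It is also orthogonal to the cuspidal functions, because the adjoint of $\Av^m$ preserves them. Hence it is zero. The function $f_{\mr{cusp}}$ is a sum of restrictions of forms in cuspidal representations. By the degree bound, $\Av^m$ kills all of these except those in twists of $\pi_n$. This completes the induction.

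Let $j=r$. The restrictions to $\B^{d+m}$ of the twists of $\pi_n$ all span the same space, which is orthogonal to the restrictions of the other cuspidal representations. The series $L(U^\circ\otimes k_n,V\otimes V^\vee,t)$ equals $\det(1-t\,\mr{Frob}^n\mid H^1_{\mr{c}})/(1-q^nt)$. Its coefficient of $t^m$ is $q^{nm}c_n$ once $m\geq\dim H^1_{\mr{c}}$. The proposition follows.
\end{proof}

\begin{cor}\label{proj}
(i) If $f$ is a virtual function on $\B^d$, then $c\cdot Pf$ is virtual on $\B$.

(ii) A function on $\B(k_n)$ which satisfies \eqref{eigen} for all $D\subset U^\circ$ belongs to $\Pi_n$.

(iii) If $\varphi$ is virtual and $\varphi_n\in\Pi_n$ for all $n$, then $\varphi^\dagger_n\in\Pi_n$ for all $n$.
\end{cor}
\begin{proof}
(i) The operator $\Av^m$ preserves virtual functions, since it sums over open subschemes of Quot schemes. So $c\cdot Pf$ is virtual on $\B^{d-m}$ for $m\geq m_0$. For a closed point $x\in U$, the isomorphism $\M\mapsto\M(x)$ multiplies elements of $\Pi_n$ by $\det(\mr{Frob}_x\mid V)^n$. This gives the remaining components.

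(ii) Such a function $\varphi$ equals $c_n^{-1}q^{-nm}\Av^m\varphi$ for large $m$, so it is cuspidal. It has a central character by the case $i=r$. We conclude by strong multiplicity one \cite{PS}.

(iii) Given $D\in U_m(k_n)$, replace $k$ by $k_n$. The operator $T_{D,i}$ is a normalized smooth pull-back followed by summation along a projective morphism. Its eigenvalue has weight $0$. By \ref{dagger}, both sides of \eqref{eigen} commute with $\dagger$, and (ii) applies.
\end{proof}

\subsection{Whittaker expansion and Whittaker averaging}
\subsubsection{}
Fix a rational differential $\omega$ on $X$ with neither zero nor pole at $y$. Let $\mathsf{N}\subset\GL_r$ be the group of upper unipotent matrices, and $\mathsf{P}$ the group of matrices with last row $(0,\dots,0,1)$. Put $\Psi(u):=\psi\bigl(\sum_{x,j}\mr{Res}_x(u_{j,j+1}\omega)\bigr)$ for $u\in\mathsf{N}(\mb{A}_n)$, the residues being traced down to $k_n$. For a smooth function $f$ on $\GL_r(F_n)\backslash\GL_r(\mb{A}_n)$, let
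\[
W_f(g):=\int_{\mathsf{N}(F_n)\backslash\mathsf{N}(\mb{A}_n)}f(ug)\Psi(u)^{-1}du ,
\]
with total mass $1$. If $f$ is cuspidal, then $f(g)=\sum_{\gamma}W_f(\gamma g)$, where $\gamma$ runs over $\mathsf{N}(F_n)\backslash\mathsf{P}(F_n)$ (\cite{Sh}, \cite{PS}).

\begin{lem}\label{expansion}
Let $a$ be an $\ell$-adically virtual function on $\B$. Let $a'$ be a function such that $a'_n$ is cuspidal and $W_{a'_n}=W_{a_n}$ for all $n$. Then $a'$ is $\ell$-adically virtual.
\end{lem}
\begin{proof}
Let $Y\to\B$ be a morphism from a quasi-projective scheme, given by a bundle $\M$ on $X\times Y$. After stratifying $Y$, we may choose a line subbundle $\mc{F}_1\subset\M$. Let $Z$ be the $Y$-scheme of complete flags of subbundles $\mc{F}_1\subset\dots\subset\mc{F}_r=\M$ together with nonzero maps
\[
\theta_j\colon\mr{gr}_j\to\mr{gr}_{j+1}\otimes\Omega_X(N),\qquad 1\leq j<r .
\]
These maps bound the degrees of the $\mc{F}_j$ from below, so $Z$ is quasi-projective.

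Represent a point of $Y(k_n)$ by an element $g$ such that the last basis vector generates $\mc{F}_1$ generically. The classes $\gamma$ then correspond to the flags extending $\mc{F}_1$, together with nonzero rational maps $\theta_j$. Namely, the rows of $\gamma$ trivialize the graded pieces generically, and $\theta_j$ is multiplication by $\omega$ in these trivializations. The value $W_a(\gamma g)$ vanishes unless $\Psi$ is trivial on $\mathsf{N}(\mb{A}_n)\cap\gamma gK(N)(\gamma g)^{-1}$. This condition says that the poles of the $\theta_j$ are bounded by $N$. Hence $a'|_Y$ is the sum of $W_a$ along the fibers of $Z\to Y$, and it suffices to show that $W_a$ is virtual on $Z$.

For $z\in Z$, consider the group scheme over $X$ of automorphisms of the flagged bundle which are trivial on the graded pieces and modulo $N$. A torsor $\tau$ under this group gives a twisted bundle $\M^\tau\in\B$. It also gives classes $\tau_j\in\mr{Ext}^1(\mr{gr}_{j+1},\mr{gr}_j(-N))$. The integral $W_a(z)$ is the mean value of
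\[
a(\M^\tau)\,\psi\bigl(-\textstyle\sum_j\langle\theta_j,\tau_j\rangle\bigr)
\]
over the groupoid of these torsors. This expression is a virtual function on the stack of pairs $(z,\tau)$. By the lower central series, that stack is an iterated torsor over $Z$ under quotients $[E^1/E^0]$ of vector bundles. At each stage the torsor is Zariski locally trivial. The mean value over its fibers is then $q^{-n\,\mr{rk}E^1}$ times the sum over the fibers of $E^1$. This operation preserves virtual functions.
\end{proof}

\subsubsection{}
Let $\varpi$ be a uniformizer at $y$, and put $\rho:=(r-1,\dots,1,0)$. Let $I$ be the group of integral matrices at $y$ whose reduction lies in $\mathsf{N}$, and put
\[
\chi(u):=\sum_j\mr{Res}_y(\varpi^{-1}u_{j,j+1}\omega)\qquad(u\in I).
\]
We regard $I$ as a group scheme over $k$. Let $O$ be the $I$-orbit of $\varpi^\rho$ in the affine Grassmannian at $y$. It is an affine space, on which the integral points of $\mathsf{N}$ act transitively, and $\chi$ descends to a function on $O$.

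Let $\widetilde{\B}\to\B$ classify the trivializations of $\M$ along $ry$. Right multiplication defines a morphism $\widetilde{\B}\times\overline{O}\to\B$. The induced morphism $\mu\colon\widetilde{\B}\times\overline{O}\to\B\times\overline{O}$ is smooth, since over each point of $\overline{O}$ it forgets a conjugate level structure. Let $e'$ be the relative dimension of $\widetilde{\B}\times O\to\B$. For a function $f$ on $\B(k_n)$, define a function on $\widetilde{\B}(k_n)$ by
\[
(\Theta f)(g):=(-1)^{e'}q^{-ne'/2}\sum_{z\in O(k_n)}\psi(-\chi(z))\,f(gz).
\]
It transforms under $I(k_n)$ by $\psi\circ\chi$. The operator $\Theta$ commutes with the Hecke operators at the places of $U^\circ$.

\begin{prop}\label{theta}
(i) Let $M$ be a simple $\ell$-adic module of weight $w$. Then $\Theta t_M$ is the trace function of a module pure of weight $w$. In particular, $\Theta$ commutes with $\dagger$ and preserves functions of negative weight.

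(ii) If $\Theta f=0$, then $W_f=0$. In particular, $\Theta$ is injective on cuspidal functions.

(iii) Let $f$ be a function with finite support on $\B(k_n)$, and let $D\in U_m(k_n)$ be contained in $U^\circ$. Then $\|T_{D,i}\Theta f\|_n\leq2^{rm}\|\Theta f\|_n$.
\end{prop}
\begin{proof}
(i) Let $\mc{L}$ be the Artin--Schreier sheaf on $O$ defined by $-\chi$. We recall why its $!$- and $*$-extensions to $\overline{O}$ agree (cf.\ \cite[\S3]{BGMRR}). Over $\overline{k}$ the situation is a product over the points above $y$, so we may assume that $y$ is rational. The orbits in $\overline{O}\setminus O$ are those of elements $\varpi^\lambda$ with $\lambda\neq\rho$ whose dominant rearrangement is $\leq\rho$. Such a $\lambda$ is not strictly decreasing. So some simple root subgroup stabilizes $\varpi^\lambda$, and $\chi$ is nontrivial on it. By equivariance, the $*$-extension vanishes on these orbits.

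Let $\overline{\mc{L}}$ be the common extension. Up to shift and twist, the pull-back of $M\boxtimes\overline{\mc{L}}$ by $\mu$ is a module pure of weight $w$. Its push-forward to $\widetilde{\B}$ has trace function $\Theta t_M$, and is pure because $\overline{O}$ is projective. It is also both the $!$- and the $*$-push-forward of a module along the affine morphism $\widetilde{\B}\times O\to\widetilde{\B}$. By Artin's theorem \cite[4.1.1]{BBD}, it is a module.

(ii) Let $g$ have trivial components above $y$. For integral $u\in\mathsf{N}$, we have $\Psi(\varpi^{-\rho}u\varpi^\rho)=\psi(\chi(u))$. So $W_{\Theta f}(g\varpi^{-\rho})$ is a nonzero multiple of $W_f(g)$, and $W_f(g)=0$.

Let $S$ be a spherical Hecke operator at the places above $y$. It is induced by an element of the Bernstein center \cite{Be}, which commutes with $\Theta$. Hence $\Theta Sf=0$, and $(SW_f)(g)=0$. Take for $S$ the double coset of $\varpi^\lambda$ with $\lambda$ dominant. Then $(SW_f)(g)$ is a nonzero multiple of $W_f(g\varpi^\lambda)$, plus a combination of the values at smaller dominant $\lambda$. By induction all these values vanish. The values at nondominant $\lambda$ vanish for any spherical Whittaker function. By the Iwasawa decomposition, $W_f=0$.

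(iii) The space $L^2(\GL_r(F_n)\backslash\GL_r(\mb{A}_n))$ is a direct integral of representations unitarily induced from discrete representations of Levi subgroups \cite{MW2}. Consider one which has $K_n$-fixed vectors. If the inducing representation is cuspidal, it is tempered at the places of $U$ by \cite[VI.10]{Laf}. In that case $T_{D,i}$ acts by a scalar of absolute value at most $2^{rm}$.

Otherwise, we use the description of the discrete spectrum in \cite{MW1}. At a place above $y$, the local component is a subquotient of a representation induced from an unramified character of a parabolic subgroup $Q$ which is not a Borel subgroup. The invariants of this induced representation under the first congruence subgroup are the functions on $Q\backslash\GL_r$ over the residue field. The stabilizer of a point of each $\mathsf{N}$-orbit there contains a simple root subgroup. So no nonzero vector transforms by $\psi\circ\chi$, and $\Theta f$ has no component in this part of the spectrum.
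\end{proof}

\section{Langlands correspondence}\label{langlands}

\subsection{Hecke eigenmodules}
\subsubsection{}\label{defeigen}
Consider the stack of triples $(D,\M,\M')$, where $D\in U_m$, $\M\in\B$, and $\M'$ is a modification of type $i$ at $D$. Put $e:=mi(r-i)$. The morphism $h_1$ to $U_m\times\B$ given by $(D,\M)$ is projective and smooth of relative dimension $e$. The morphism $h_2$ to $\B$ given by $\M'$ is smooth of relative dimension $e+m$. For a module $A$ on $\B$, we put
\[
\mr{H}^\nu_{i,m}(A):=\mathscr{H}^\nu\bigl(h_{1+}h_2^*A\bigr)(e/2).
\]
This makes sense on every quasi-projective scheme smooth over $U_m\times\B$. By base change, it defines a module on $U_m\times\B$.

A nonzero module $A$ on $\B$ is an \emph{eigenmodule} for $\E$ if, for all $i$ and $m$,
\[
\mr{H}^0_{i,m}(A)\cong(\wedge^i\E)^{(m)}[m]\boxtimes A,
\qquad \mr{H}^\nu_{i,m}(A)=0\quad(\nu\neq0).
\]
We call an eigenmodule \emph{simple}, or \emph{geometrically simple}, if its restriction to every $\B^d$ is so. Put
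\[
\varphi_A(\M):=(-1)^{(r-1)\deg\M}\,t_A(\M).
\]
Since $e\equiv mi(r-1)\pmod 2$, the function $\varphi_A$ satisfies \eqref{eigen}. So $\varphi_{A,n}\in\Pi_n$ for all $n$, by Corollary \ref{proj} (ii).

\begin{thm}\label{main}
Let $(N,H)$ be a level. Let $\E$ be a geometrically irreducible overconvergent $F$-isocrystal of rank $r$ on $X\setminus N$, with determinant of finite order. Let $\Pi_n$ be the space of cusp forms of this level attached to $\E$ over $k_n$.
\begin{enumerate}
\item\label{dich} Let $M$ be a simple holonomic module of weight $0$ on $\B^d$. Then exactly one of the following holds:
\begin{enumerate}
\item $\|Pt_M\|_n=O(q^{-n/2})$;
\item $M$ is the restriction of a simple eigenmodule for $\E$, which is unique up to isomorphism.
\end{enumerate}
\item\label{basis} The functions $\varphi_A$, where $A$ runs over the simple eigenmodules for $\E$, form a $\mb{Z}$-basis of the group of virtual functions $\varphi$ on $\B$ such that $\varphi_n\in\Pi_n$ for all $n$.
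\item\label{span} The space $\Pi_1$ has a basis consisting of functions $\varphi_{A,1}$, where the $A$ are geometrically simple eigenmodules for $\E$.
\end{enumerate}
The same holds for a lisse $\Ql$-sheaf $\E$ and perverse sheaves.
\end{thm}

\subsection{Proof of the theorem}
\subsubsection{Proof of \eqref{dich}}
If (b) holds, then $Pt_M$ restricts to $t_M$ on $\B^d$, so (a) fails by \ref{orth}. The uniqueness in (b) follows from Lemma \ref{cusp} (ii) and (F3). It remains to show that (a) or (b) holds. Put $f:=Pt_M$, so that $f_n\in\Pi_n$.

\begin{step}[The leading term]
By Corollary \ref{proj} (i), $cf$ is virtual. Its norm on each component is bounded, so its constituents have weights $\leq0$. These weights are integers, since $M$ is a constant twist of a pure module and the functors involved preserve mixedness. The constituents of weight $0$ on $\B^{d'}$ all meet $\U^{d'}$, because $f$ is supported there.

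Let $\sum_\alpha n_\alpha t_{M_\alpha}$ be the part of weight $0$ of $cf|_{\B^d}$, and let $n_M$ be the coefficient of $M$ in it. We have $\langle t_M,f|_{\B^d}\rangle_n=\|f\|_n^2$ and $c_n\to1$. By \ref{orth},
\[
n_M=\sum_\alpha n_\alpha^2 .
\]
The $n_\alpha$ are integers, so the part of weight $0$ is either $0$ or $t_M$. In the first case (a) holds. From now on we assume the second case.

The norm of $f$ is the same on all components. So the part of weight $0$ of $cf$ on $\B^{d'}$ is $\epsilon_{d'}t_{A^{d'}}$, with a sign $\epsilon_{d'}$ and a simple module $A^{d'}$ with coefficients in $\Lambda$. Here $A^d=M$. Let $a$ be the function on $\B$ formed by these parts. Then $a^\dagger=a$, and $c(a-f)$ is virtual of negative weight. In the next two steps we regard all functions as $\ell$-adic.
\end{step}

\begin{step}[The function $\Theta a$ is an eigenfunction]
Let $D\in U_m(k_{n})$ be contained in $U^\circ$. We show that $\Theta a_n$ satisfies \eqref{eigen} for $D$. After extending $k$, we may assume that $D$ is rational. Put
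\[
S:=T_{D,i}-t_{(\wedge^i\E)^{(m)}}(D),\qquad \xi:=S\Theta a .
\]
The function $\xi$ is virtual. It is fixed by $\dagger$, by \ref{dagger} and Proposition \ref{theta} (i). Since $Sf=0$, we have $c\xi=S\Theta\bigl(c(a-f)\bigr)$.

On a given quasi-compact open substack of $\widetilde{\B}$, the right side equals $S\Theta h$. Here $h$ is the restriction of $c(a-f)$ to a large quasi-compact open substack, extended by zero. The function $h$ has negative weight, hence so does $\Theta h$. Since $\Theta h$ has quasi-compact support, $\|\Theta h\|_n\to0$. By Proposition \ref{theta} (iii), $\|S\Theta h\|_n\to0$. Thus $\xi$ has negative weight. Being fixed by $\dagger$, it is zero.
\end{step}

\begin{step}[The function $a$ is an eigenfunction]
Fix $m\geq m_0$, and put $a'_n:=c_n^{-1}q^{-nm}\Av^ma_n$. By Proposition \ref{av}, $a'_n$ is cuspidal. By Step 2, $\Av^m$ acts on $\Theta a_n$ by $c_nq^{nm}$, so
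\[
\Theta a'=\Theta a .
\]
Proposition \ref{theta} (ii) gives $W_{a'}=W_a$. By Lemma \ref{expansion}, $a'$ is virtual. This is the point where the denominator $c$ disappears.

Since $\Theta$ is injective on cuspidal functions, Step 2 shows that $a'$ satisfies \eqref{eigen} for $D\subset U^\circ$. By Corollary \ref{proj} (ii) and (iii), both $a'_n$ and $a'^\dagger_n$ lie in $\Pi_n$. Now
\[
\Theta(a'^\dagger)=(\Theta a')^\dagger=(\Theta a)^\dagger=\Theta a=\Theta a' ,
\]
so $a'^\dagger=a'$.

By Proposition \ref{av}, the restriction of $a'-f$ to $\B^{d'}$ is that of $P\bigl((a-f)|_{\B^{d'+m}}\bigr)$. The norm of $a-f$ tends to $0$ on every quasi-compact open substack. So the same holds for $a'-f$, and for $a'-a$. Thus $a'-a$ has negative weight and is fixed by $\dagger$. We conclude that $a=a'$, and that $a_n\in\Pi_n$ for all $n$.
\end{step}

\begin{step}[From functions to modules]
Let $A$ be the module on $\B$ with components $A^{d'}$. We work on $U_m\times Y$, where $[Y/\GL_{m'}]$ is a quasi-compact open substack of $\B^{d'}$ containing $\U^{d'}$. The complex $h_{1+}h_2^*A(e/2)$ is pure of weight $m$. By Step 3, its trace function is $(-1)^e\epsilon_{d'}\epsilon_{d'+im}$ times that of
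\[
G_{i,m}:=(\wedge^i\E)^{(m)}[m]\boxtimes A ,
\]
a nonzero module pure of weight $m$. The modules $\mr{H}^\nu_{i,m}(A)$ have distinct weights $m+\nu$. By (F3), they vanish for $\nu\neq0$, the sign is $+1$, and $\mr{H}^0_{i,m}(A)$ has the same constituents as $G_{i,m}$.

Tensor products of semisimple smooth objects are semisimple, and so are exterior products of semisimple modules. Semisimplicity can also be checked on a finite \'etale Galois covering. Thus $G_{i,m}$ is semisimple, and it suffices to show that $\mr{H}^0_{i,m}(A)$ is semisimple. Indeed, the resulting isomorphism descends to the stack by Lemma \ref{descent}. It extends uniquely to larger open substacks, since every simple summand meets $U_m\times\U^{d'}$.
\end{step}

\begin{step}[Semisimplicity]
The module $G_{1,1}$ is simple, which settles the case $i=m=1$. Let $m=1$, and assume the result for $i-1$. Let $Z$ be the scheme over $U\times Y$ of chains $\M\subset\M'\subset\M''$ of modifications of types $1$ and $i-1$ at the same point $x\in U$. It is smooth over $\B$ through $\M''$. By base change, the projection formula and the induction hypothesis, the push-forward of $A_Z$ to $U\times Y$ is $(\E\otimes\wedge^{i-1}\E)\boxtimes A_Y$, up to shift and twist. This is semisimple.

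Let $Q$ be the scheme over $U\times Y$ of bundles $\M''\supset\M$ such that $\M''/\M$ has length $i$ and is supported in $U$. It is also smooth over $\B$ through $\M''$. Let $Q_0\subset Q$ be the closed subscheme of modifications of type $i$ at $x$. The proper morphism $u\colon Z\to Q$ is a $\mb{P}^{i-1}$-bundle over $Q_0$ and is injective elsewhere. Moreover $\dim Z-\dim Q_0=2(i-1)$, so $u$ is semismall. Hence, over each connected component of $Y$, the complex $u_+\Lambda[\dim Z]$ is a pure module with two constituents. One is $\Lambda_{Q_0}[\dim Q_0](1-i)$, and the other has larger support. For $\Ql$ this follows from the decomposition theorem. For $\Qp$ it then follows from (F2)--(F4), since the trace functions agree.

By (F2) this module splits after forgetting Frobenius. The splitting is unique because the supports differ, so it respects Frobenius. By the projection formula, $\mr{H}^0_{i,1}(A)$ is, up to twist, a direct summand of the push-forward of $A_Z$. So it is semisimple.

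For general $m$, we pull back to the Galois covering of $U_m$ by ordered configurations. The Hecke correspondence becomes a composition of $m$ correspondences with $m=1$. So $\mr{H}^0_{i,m}(A)$ becomes $(\wedge^i\E)^{\boxtimes m}[m]\boxtimes A$, which is semisimple. Thus $A$ is an eigenmodule, and (b) holds. \qed
\end{step}

\subsubsection{Proof of \eqref{basis}}
Distinct simple eigenmodules have distinct restrictions to $\B^d$, so the $\varphi_A$ are linearly independent. Let $\varphi\neq0$ be virtual with $\varphi_n\in\Pi_n$. By Lemma \ref{cusp}, $\varphi|_{\U^d}\neq0$. Let $M$ be a constituent of $\varphi|_{\U^d}$ of largest weight, extended to a simple module on $\B^d$. After a constant twist, we may assume that this weight is $0$. Then $\|\varphi\|_n$ is bounded and $(t_M,\varphi|_{\B^d})\neq0$. Since
\[
|\langle t_M,\varphi|_{\B^d}\rangle_n|\leq\|Pt_M\|_n\,\|\varphi\|_n ,
\]
case (a) of \eqref{dich} is excluded. So $M$ extends to a simple eigenmodule $A$. Subtracting an integer multiple of $\varphi_A$ from $\varphi$ lowers the number of constituents on $\U^d$. We conclude by induction. \qed

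\subsubsection{Proof of \eqref{span}}
For $b\in\B^d(k)$, let $\delta_b$ be the sum of the constant function $1$ along the fibers of $b\colon\mr{Spec}(k)\to\B^d$. It is virtual, and its value for $n=1$ is a nonzero multiple of the characteristic function of $b$. By Corollary \ref{proj} (i) and \eqref{basis}, $c\cdot P\delta_b$ is a combination of functions $\varphi_A$. Since $c_1\neq0$, the $\varphi_{A,1}$ span $\Pi_1$.

Suppose that $A|_{\B^{d'}}$ is not geometrically simple for some $d'$. Then Frobenius permutes the geometric constituents of its companion without fixed points. So $\varphi_{A,1}$ vanishes on $\B^{d'}$, hence everywhere by Lemma \ref{cusp} (ii). Thus the geometrically simple eigenmodules already span $\Pi_1$. \qed

\subsection{A few applications}

\begin{cor}
Let $A$ be any eigenmodule for $\E$. Then $A|_{\B^d}$ has finite length, and each of its simple subquotients extends to an eigenmodule for $\E$.
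\end{cor}
\begin{proof}
Apply Theorem \ref{main} \eqref{basis} to $\varphi_A$, and use Lemma \ref{descent}.
\end{proof}

\begin{cor}\label{canonical}
Assume that $\dim\Pi_n=h$ for all $n$. Then, up to constant twist, there are exactly $h$ simple eigenmodules for $\E$. They are geometrically simple, and their functions form a basis of $\Pi_n$ for every $n$.
\end{cor}
\begin{proof}
Take geometrically simple eigenmodules of weight $0$ over some $k_m$, no two of which are constant twists of each other. By \ref{orth}, their functions are asymptotically orthonormal. So there are at most $h$ of them. By Theorem \ref{main} \eqref{span}, there are $h$ such modules $A_1,\dots,A_h$ over $k$. Up to twist, these are therefore all of them over every $k_m$. The same statement over $k_m$ shows that they span $\Pi_m$. Finally, a simple eigenmodule of weight $0$ has its function in this span, so it is not asymptotically orthogonal to all the $A_j$. By \ref{orth}, it is a constant twist of one of them.
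\end{proof}

\subsubsection{}
Here are two cases where the hypothesis of Corollary \ref{canonical} holds.

(i) Let $N$ be the conductor of $\E$, and let $H$ be the stabilizer of the row vector $(0,\dots,0,1)$. Then $h=1$ by \cite{JPS} and \cite{Ma}. So, whatever the ramification of $\E$, the newforms over all the fields $k_n$ are, up to nonzero scalars, the signed trace functions of a single geometrically simple arithmetic $\mathscr{D}$-module.

(ii) Let $N$ be a sum of distinct rational points at which $\E$ has unipotent monodromy, and let $H$ be a Borel subgroup. Then $h=\prod_{x\in N}\bigl(r!/\prod_jm_{x,j}!\bigr)$, where the $m_{x,j}$ are the sizes of the Jordan blocks at $x$. We obtain a canonical basis, up to scalars, of the Iwahori invariants. With one block at each point, this is the situation of \cite{He} in arbitrary rank.

\begin{rem}
(i) By K. S. Kedlaya's theorem on crystalline companions \cite{Ke2}, every simple $\ell$-adic module is the companion of a $p$-adic one. Together with Theorem \ref{main} \eqref{dich}, this gives a bijection between the simple eigenmodules for $\E$ and those for $V$, at every level. That theorem is not used elsewhere in this paper.

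(ii) We have not treated isocrystals which become reducible over an extension of $k$, for which Eisenstein series intervene, nor infinite ground fields. Our eigenmodules are cuspidal in the sense that their trace functions are. We do not prove that the constant term functors kill them.
\end{rem}

\end{document}
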